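\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\db}{\bar\partial}
\newcommand{\jj}{\mathsf j}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\NS}{NS}
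\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\title{Singular Lagrangian branes and hyperholomorphic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $(X,\sigma)$ be a projective holomorphic symplectic manifold of $K3^{[n]}$-type. We consider stable sheaves with Lagrangian support whose Mukai vector lies in the middle cohomology. The support may be singular, reducible or non-reduced. We show that a Fourier--Mukai transform takes any finite set of such sheaves to stable hyperholomorphic twisted vector bundles.

It follows that these sheaves span a formal dg category, and that their moduli spaces have smooth holomorphic symplectic normalisations. The main ingredient is a theorem on the stability of integral transforms of highly twisted sheaves, valid in every dimension.
\end{abstract}
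\tableofcontents

\section{Introduction}

Let $(X,\sigma)$ be a projective holomorphic symplectic manifold of $K3^{[n]}$-type, $n\ge2$. Lagrangian submanifolds of $X$ owe their good behaviour to Hodge theory, which is no longer available once they degenerate. We show that its main consequences survive arbitrary singularities, provided one works with stable sheaves.

\subsection{Lagrangian D-branes}

Fix an ample class $A$ and a class $D\in\NS(X)_\Q$. The case $D=0$ is the main one. A \emph{Lagrangian sheaf} is a non-zero pure sheaf $F$ of dimension $n$ such that $\sigma$ vanishes on the smooth locus of its reduced support. Write
$$v^D(F)=e^{-D}\ch(F)\sqrt{\td_X}=[F]+w(F)+\cdots,\qquad [F]\in H^{2n}(X,\Q),\quad w(F)\in H^{2n+2}(X,\Q).$$

\begin{definition}
A \emph{brane} is a Lagrangian sheaf $F$ such that $v^D(F)=[F]$ and $w(F')\cdot A^{n-1}<0$ for every saturated subsheaf $0\ne F'\subsetneq F$.
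\end{definition}

The second condition is slope stability. The first says that $F$ looks numerically like a bundle of half-densities. Indeed, by Riemann--Roch, a line bundle $\mathcal L$ on a connected Lagrangian submanifold $L$ is a brane whenever $c_1(\mathcal L)=\frac12c_1(K_L)+D|_L$. For $D=0$ this includes the square roots $K_L^{1/2}$. Any slope stable flat limit of branes is a brane.

Mladenov \cite{Mla} studies the dg category spanned by the sheaves $K_L^{1/2}$. His main theorem is that it is formal for a countable collection of compact K\"ahler Lagrangian submanifolds with pairwise clean intersections. On our manifolds we need no hypothesis on the intersections, the singularities, the multiplicities or the ranks.

\begin{theorem}[Theorem \ref{formal}]\label{main1}
The full dg subcategory of $\mathbf D^b_{\mathrm{dg}}(X)$ spanned by all branes is formal.
\end{theorem}

\subsection{Moduli of branes}

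Donagi and Markman \cite{DM} found a symplectic form on the moduli space of line bundles on smooth Lagrangians. The natural compactification of that space consists of sheaves on singular Lagrangians, and one would like to know whether it is smooth and symplectic; see \cite[\S4]{BMS}.

\begin{theorem}[Theorem \ref{moduli}]\label{main2}
Let $\M$ be the moduli space of branes with a given class $[F]$. Then $\M$ has quadratic singularities. The normalisation of $\M_{\mathrm{red}}$ is smooth and carries a holomorphic symplectic form.
\end{theorem}

\begin{corollary}\label{compact}
Let $\mathcal N$ be an irreducible component of Simpson's moduli space of semistable sheaves on $X$ which contains a brane. Suppose that every sheaf in $\mathcal N$ has rank one on an integral support. Then the normalisation of $\mathcal N$ is a smooth projective holomorphic symplectic variety.
\end{corollary}

The hypothesis holds, for example, if $[F]$ is not the sum of two non-zero effective Lagrangian classes. The model case is that of the Fano surfaces of hyperplane sections of a cubic fourfold. There Bottini \cite{Bot} obtained in this way the tenfold of Laza, Sacc\`a and Voisin \cite{LSV}.

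\subsection{Branes as hyperholomorphic bundles}

Both theorems come from a duality which removes the singularities.

\begin{theorem}[Theorem \ref{dual}]\label{main3}
Let $F_1,\dots,F_m$ be branes. There are a projective manifold $Y$ of $K3^{[n]}$-type, an ample class $H$ on $Y$, and a Fourier--Mukai functor to twisted sheaves on $Y$ with the following properties. The functor is defined and fully faithful on complexes supported on $\bigcup\operatorname{Supp}F_i$. It takes each $F_i$ to a slope stable twisted vector bundle which is hyperholomorphic for $H$.
\end{theorem}

\subsection{A stability criterion for integral transforms}

The functor in Theorem \ref{main3} is a high twist by an ample class followed by an equivalence of Markman \cite{Mar}. The condition $v^D(F)=[F]$ gives the image the Chern classes of a hyperholomorphic bundle. What has to be proved is that the image is stable. We restrict it to a curve and apply the following general result, in which no symplectic form appears.

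\begin{theorem}[Theorem \ref{stab}]\label{main4}
Let $Z$ be a projective subscheme of a moduli space of stable bundles on a curve $C$, polarised by the theta class, with a universal bundle $\U$ on $Z\times C$. Let $p\colon Z\times C\to C$ be the projection and let $F$ be a pure sheaf of positive dimension on $Z$. Suppose that for each saturated $0\neq F'\subsetneq F$ the bundle $p_*(F'(k)\otimes\U)$ has smaller slope than $p_*(F(k)\otimes\U)$ for all large $k$. Then $p_*(F(k)\otimes\U)$ is stable for all large $k$.
\end{theorem}

\subsection{Context}

\subsubsection{Lagrangian sheaves and hyperholomorphic bundles}
The idea of turning Lagrangian sheaves into hyperholomorphic bundles by a derived equivalence comes from the theory of atomic sheaves \cite{Bec}. Bottini \cite{Bot} and Guo--Liu \cite{GL} carry it out for particular atomic Lagrangians, using Lagrangian fibrations. We assume neither atomicity nor the existence of a fibration.

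The Hodge theory of hyperholomorphic bundles is due to Verbitsky \cite{V1}. Formality of their endomorphism algebras is proved in \cite{Bec,MO}. That their moduli spaces have smooth normalisations also goes back to Verbitsky \cite{V1,V2}; see \cite{OG} for a recent application.

\subsubsection{Preservation of stability}
Theorem \ref{main4} has predecessors for K3 and abelian surfaces \cite{Yos} and for Picard bundles \cite{EL}. Our proof is analytic. It borrows three ideas: H\"ormander's estimate as Berndtsson applies it to direct images \cite{Ber}, Demailly's concentration of Monge--Amp\`ere mass \cite{Dem}, and Calabi's rigidity argument \cite{Cal}.

\subsubsection{Scope}
The results of \cite{Mla} concern arbitrary holomorphic symplectic manifolds, and ours do not. We need Markman's kernel (Theorem \ref{markman}). Similar kernels for other deformation types appear in \cite{DWZ,HS}, but we have not checked that they have all the properties used here. We prove nothing about the Floer-theoretic conjectures in \cite{Mla}. The only result of that paper which we use is the criterion for formality in terms of Kaledin classes.

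\subsection{Plan}
In \S\ref{sec1} we prove the stability criterion. In \S\ref{sec2} we recall twisted sheaves, hyperholomorphic bundles and Markman's equivalences. In \S\ref{sec3} we construct the transform of a brane and deduce the results on formality and moduli.

\section{Stability of integral transforms on a curve}\label{sec1}

\subsection{Families of stable bundles}

Let $C$ be a smooth projective curve with an area form $dc$ of mass $1$. For a $1$-form $\xi$ of pure type we set $|\xi|^2dc=|\frac{i}{2\pi}\xi\wedge\bar\xi|$. Homomorphisms carry the Hilbert--Schmidt norm, and $\|\cdot\|$ is the $L^2$ norm over $C$. If a Hermitian holomorphic bundle has Chern connection $\nabla=\nabla'+\db$ and curvature $\frac{i}{2\pi}\Theta=K\,dc$, then
\begin{equation}\label{bochner}
\|\nabla's\|^2-\|\db s\|^2=\langle Ks,s\rangle .
\end{equation}
A stable bundle is always given its Narasimhan--Seshadri metric, for which $K$ is the slope.

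Let $M$ be the moduli space of stable bundles of rank $u$ and slope $\mu_0$ on $C$. Let $Z\subset M$ be a projective subscheme with a universal bundle $\U$ on $Z\times C$, and let $q,p$ be the projections to $Z,C$. Put $R_x=\U_x^\vee$. Using a partition of unity, choose Narasimhan--Seshadri metrics on the $\U_x$ which extend smoothly to local universal families over $M$.

A tangent vector $\partial_a$ to $M$ at $x$ corresponds to a harmonic $(0,1)$-form $\kappa_a$ with values in $\End R_x$. This is the mixed component $\Theta(\partial_a,\cdot)|_C$ of the curvature of $\U^\vee$. For any other metric on the family, the mixed component differs from $\kappa_a$ by a $\db$-exact form. The Weil--Petersson K\"ahler form of $M$ is
$$\omega=\tfrac{i}{2\pi}\sum g_{a\bar b}\,dz^a\wedge d\bar z^b,\qquad g_{a\bar b}=u^{-1}\langle\kappa_a,\kappa_b\rangle ,$$
and we write $d$ for its distance function. Define the theta class on $Z$ by
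\begin{equation}\label{theta}
u\,\theta=\mu_0\,c_1(\U|_{Z\times c})-q_*\ch_2(\U).
\end{equation}
By Chern--Weil theory, $\omega$ represents $\theta$ on every manifold mapping to $Z$.

We assume given a very ample line bundle $\mathcal L$ on $Z$ with $c_1(\mathcal L)=a_0\theta$, $a_0>0$. For $k\in a_0\mathbf Z$ and a coherent sheaf $G$ on $Z$, put
$$G(k)=G\otimes\mathcal L^{k/a_0},\qquad E_k(G)=p_*\big(q^*G(k)\otimes\U\big).$$
For a sheaf $S$ on $C$ put $\df S=\mu_0\rk S-\deg S$ and $\epsilon(S)=\df S/\rk S$. Let $G$ have dimension $n$ and multiplicity $e(G)=\theta^n\cdot[G]$. By Riemann--Roch the rank and degree of $E_k(G)$ are polynomials for large $k$, and
\begin{equation}\label{rr}
\rk E_k(G)=u\,e(G)\frac{k^n}{n!}+O(k^{n-1}),\qquad \epsilon(E_k(G))=\frac nk+O(k^{-2}).
\end{equation}
Below, $k$ tends to infinity through a subset of $a_0\mathbf N$.

\subsection{Estimates independent of the rank}

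The constants implied by $\lesssim$ in this subsection depend only on $C$ and $Z$.

\begin{lemma}\label{est}
Let $x,x'\in Z$.
\begin{enumerate}
\item For a section $T$ of $\End R_x$ and $l\in\{1,2,\infty\}$, we have $\|T-u^{-1}\int\tr T\,dc\|_{L^l}\lesssim\|\nabla T\|_{L^l}$.
\item For a section $T$ of $\Hom(R_{x'},R_x)$, we have $d(x,x')\|T\|\lesssim\|\nabla T\|$.
\item Suppose a Hermitian holomorphic bundle of any rank has $-\eta\le K\le\eta$ with $\eta\le1$. Then its holomorphic sections satisfy $\sup|s|\lesssim\|s\|$ and $\sup|\nabla s|\lesssim\sqrt\eta\,\|s\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement is the Poincar\'e inequality for a compact family of flat bundles whose parallel sections are the scalars.

The second holds away from the diagonal by compactness. Near the diagonal, $R_{x'}$ is $R_x$ with its connection changed by $\xi+O(d^2)$, where $\xi$ is harmonic of size comparable to $d=d(x,x')$. Write $T=t+T_0$ with $t$ the mean scalar. Since $\xi$ is orthogonal to exact forms, the first statement gives
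$$\|T_0\|+d|t|\lesssim\|\nabla T\|+d\|T_0\|+d^2|t|.$$
This suffices for small $d$.

For the third, \eqref{bochner} gives $\|\nabla s\|^2\le\eta\|s\|^2$, and $|\db\nabla's|\lesssim\eta|s|$. In the radial gauge on a coordinate disc, the connection matrix is bounded in operator norm. The Cauchy--Pompeiu formula holds for functions with values in a Hilbert space. It gives first an $L^4$ bound and then $\sup|f|\lesssim\|f\|+\sup|\db f|$ for all sections $f$. Take $f=s$ and $f=\nabla's$.
\end{proof}

The next inequality, of large sieve type, is our source of lower bounds for ranks.

\begin{lemma}\label{sieve}
Let $V$ be a Hermitian bundle with a unitary connection on $C$. Let $\Sigma=\bigsqcup\Sigma_l$ be a finite measure space with a finite partition and a measurable map $i\mapsto x_i$ to $Z$. Suppose that the images of distinct $\Sigma_l$ are at distance at least $\delta$. For a measurable family of sections $s_i\colon R_{x_i}\to V$ put
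$$N=\int_\Sigma\|s_i\|^2,\qquad N'=\int_\Sigma\|\nabla s_i\|^2,\qquad N''=\sum_l\int_{\Sigma_l\times\Sigma_l}\|s_i^*s_{i'}\|^2,$$
and assume these are finite. Then $N-\sqrt{N''\rk V}\lesssim N'/\delta^2$.
\end{lemma}
\begin{proof}
The $s_i$ define a field of Hilbert--Schmidt operators $B\colon\int^\oplus R_{x_i}\to V$ over $C$. Let $T=(B^*B)^{1/2}$. The inequality $\big|\,|B_1|-|B_2|\,\big|_{\mathrm{HS}}\le\sqrt2\,|B_1-B_2|_{\mathrm{HS}}$ of Araki and Yamagami \cite{AY}, applied to parallel transports, gives $\|\nabla T\|^2\le2N'$. Let $P_l$ be the projection given by $\Sigma_l$. Lemma \ref{est}(2), applied to the integral kernel of $T$, yields
$$\sum_l\|[P_l,T]\|^2=2\sum_{l\ne l'}\|P_lTP_{l'}\|^2\lesssim N'/\delta^2 .$$
Let $\pi$ be the projection onto the image of $T$, so that $\rk\pi\le\rk V$. Put $\Gamma=\sum P_lT^2P_l$. Then $\int\tr\Gamma=N$ and $\|\Gamma\|^2=N''$. Since $(1-\pi)T=0$,
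$$\int\tr\,(1-\pi)\Gamma=\sum_l\|(1-\pi)[P_l,T]\|^2\lesssim N'/\delta^2 .$$
Finally $\int\tr\pi\Gamma\le\sqrt{N''\rk V}$ by Cauchy--Schwarz.
\end{proof}

\subsection{Quotients of small rank}

\begin{proposition}\label{quot}
Let $G_k$ belong to a bounded family of sheaves of dimension at most $n$ on $Z$, and let $Q_k$ be a quotient sheaf of $E_k(G_k)$. Then $\df Q_k\le\frac{n+o(1)}k\rk Q_k$. If $n\ge1$ and $\rk Q_k=o(k^n)$, then
$$\df Q_k\le\frac{n-1+o(1)}k\rk Q_k .$$
\end{proposition}
\begin{proof}
\emph{Step 1: d\'evissage.} A non-zero coherent sheaf contains a subsheaf $\pi_*(K_{\widetilde W}\otimes\mathcal N)(-m)$, where $W$ is an associated subvariety, $\pi\colon\widetilde W\to W$ is a resolution and $\mathcal N$ is ample. Hence it has a finite filtration with such quotients. For a bounded family these filtrations can be chosen in a bounded family: construct one at a geometric generic point of the parameter space, spread it out, and use noetherian induction.

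For large $k$ the functor $E_k$ is exact on these filtrations, and $\df$ is additive. So it suffices to prove both assertions for $G=\pi_*(K_{\widetilde W}\otimes\mathcal N)$ with $\dim W=n$, with errors depending only on the volume of $W$. The case $n=0$ is the stability of $\U_x$, so let $n\ge1$. We may replace $Q_k$ by a stable quotient $Q$ of minimal slope, and assume $\epsilon=\epsilon(Q)\ge0$. Put $V=Q^\vee$.

\emph{Step 2: H\"ormander's estimate.} Let $\Omega\ge\frac k2\omega$ be a K\"ahler form on $\widetilde W$ in the class $k\theta+c_1(\mathcal N)$. Give $\mathcal N(k)$ a metric with curvature $\Omega$, and put $\tau=\tr_\Omega\omega\le 2n/k$. The curvature of $\U$ along $\widetilde W$ is bounded by a fixed multiple of $\omega$. So $\mathcal N(k)\otimes\U|_{\widetilde W\times c}$ has Nakano curvature at least $(1-O(1/k))\Omega$, and $E_k(G)$ is the bundle of its holomorphic $n$-forms. Give $E_k(G)$ the $L^2$ metric.

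Let $\Psi$ be the adjoint of $E_k(G)\to Q$. We view it as a section of $K_{\widetilde W}\otimes\mathcal N(k)\otimes\U\otimes V$ over $\widetilde W\times C$, holomorphic along $\widetilde W$. Up to a line, its restriction to $x\times C$ is a map $\Psi_x\colon R_x\to V$. Since $E_k(G)\to Q$ is holomorphic, $\nabla'_C\Psi$ is orthogonal to the holomorphic sections on each $\widetilde W\times c$. The components of $\db_{\widetilde W}\nabla'_C\Psi$ are $\pm\Psi_x\kappa_a^*$. By Lemma \ref{est}(1) for $\Psi_x^*\Psi_x$,
$$\|\Psi_x\kappa_a^*\|^2\le g_{a\bar a}\big(\|\Psi_x\|^2+O(\|\Psi_x\|\|\nabla\Psi_x\|)\big).$$
H\"ormander's estimate on each $\widetilde W\times c$, integrated over $C$, therefore gives
$$\int_{\widetilde W}\|\nabla'\Psi_x\|^2\le(1+O(1/k))\int_{\widetilde W}\tau(x)\big(\|\Psi_x\|^2+O(\|\Psi_x\|\|\nabla\Psi_x\|)\big).$$
The same inequality holds between the integrands at some $x$ with $\Psi_x\ne0$. Normalise $\|\Psi_x\|=1$. By \eqref{bochner}, $\epsilon\le\|\nabla'\Psi_x\|^2$ and $\|\nabla\Psi_x\|^2\le2\|\nabla'\Psi_x\|^2$. It follows that at this point
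\begin{equation}\label{point}
\epsilon\le(1+O(k^{-1/2}))\,\tau(x),\qquad\|\nabla\Psi_x\|^2\le8n/k .
\end{equation}
Choosing $\Omega\ge k\omega$ gives $\tau\le n/k$, which proves the first assertion.

\emph{Step 3: concentration of mass.} Suppose $\rk V=o(k^n)$. Let $\Sigma\subset W$ be the set of $x$ for which some $s\colon R_x\to V$ has $\|s\|=1$ and $\|\nabla s\|^2\le8n/k$. For such $s$, the norm $\|s^*s\|$ is bounded, by the Sobolev inequality for $|s|$. Take a maximal $\rho k^{-1/2}$-separated subset of $\Sigma$, where $\rho$ is a large constant. Lemma \ref{sieve}, with the counting measure and the partition into points, shows that this subset has $O(\rk V)$ elements. By Lelong's monotonicity formula, a ball of radius $2\rho k^{-1/2}$ meets $W$ in volume $O(k^{-n})$. Hence the closure of $\Sigma$ has a neighbourhood of volume $o(1)$.

Fix $0<\delta<\frac12$. The class $\delta k\theta+c_1(\mathcal N)$ has volume at least $(\delta k)^n\theta^n\cdot W$. So for large $k$, Yau's theorem gives a K\"ahler form $\Omega'$ in this class with $\Omega'^n\ge(k/\delta)^n\omega^n$ over $\Sigma$. Take $\Omega=(1-\delta)k\omega+\Omega'$. Over $\Sigma$, the smallest of the eigenvalues $\gamma_a\geq0$ of $\omega$ relative to $\Omega'$ is at most $\delta/k$. Hence there
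$$\tau=\sum_a\frac{\gamma_a}{1+(1-\delta)k\gamma_a}\le\frac1k\Big(\frac{n-1}{1-\delta}+\delta\Big).$$
The point in \eqref{point} lies over $\Sigma$, and $\delta$ is arbitrary. This proves the second assertion.
\end{proof}

\subsection{Subsheaves of nearly maximal slope}

Let $F$ be pure of dimension $n\ge1$. Fix a maximal chain of saturated subsheaves of $F$. Its quotients $G_i$ are torsion-free of rank one on irreducible components of the reduced support.

For $S\subset E_k(F)$ there is a smallest subsheaf $F'\subset F$ with $S\subset E_k(F')$. By Serre duality on $C$, $F'(k)$ is the image of the corresponding map $R^1q_*(p^*(S\otimes K_C)\otimes\U^\vee)\to F(k)$. We say that $S$ \emph{generates} $F'$.

\begin{proposition}\label{sub}
Let $S_k\subset E_k(F)$ be stable with $\epsilon(S_k)\le(n+o(1))/k$, and let $F_k$ be the subsheaf which it generates. Then
$$\rk S_k\ge\big(u\,e(F_k)-o(1)\big)\frac{k^n}{n!}.$$
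\end{proposition}

The idea is that each point $x$ of the support gives a subbundle of $S_k^\vee$. The slope hypothesis forces near equality in a Cauchy--Schwarz inequality. As a result these subbundles vary with $x$ like Gaussian coherent states, and the sieve counts how many of them are independent.

\begin{proof}
We may pass to subsequences freely. Replace $Z$ by the scheme-theoretic support of $F$, and choose a finite map $\nu\colon Z\to\PP^n$ with $\nu^*\OO(1)=\mathcal L$. We may assume that the set of $i$ for which $F_k$ induces a non-zero subsheaf of $G_i$ is constant. Fix a component $W$ of $Z_{\mathrm{red}}$ along which $F_k$ has generic length $r>0$. Put $V=S_k^\vee$ and $\epsilon=\epsilon(S_k)$. Since $S_k$ maps non-trivially to some $\U_x$, we have $\epsilon\ge0$.

\emph{Step 1: a flag in $V$.} Let $x\in W$ be general, so that $\nu|_W$ is \'etale at $x$ and the sheaves involved are flat over $\PP^n$ there. Almost every $x$ is general for all $k$. Let $T_x$ be the stalk at $x$ of $F_k(k)|_{\nu^{-1}\nu(x)}$. It has length $r$. We claim that $S_k\to E_0(T_x)$ is surjective for large $k$, uniformly in $x$.

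The bundle $E_0(T_x)$ is an iterated extension of $r$ copies of $\U_x$. The image $I$ has $0\le\epsilon(I)\le\epsilon$ and rank at most $ru$, so $\epsilon(I)=0$ for large $k$. If the cokernel is non-zero, it therefore maps onto $\U_x$. Now $E_0$ is fully faithful on sheaves of finite length, by induction on the length, because $\U_x$ is simple and $T_xZ\to\Ext^1(\U_x,\U_x)$ is injective. So some surjection $T_x\to\C_x$ kills $S_k$. This contradicts the minimality of $F_k$.

Dualising, and using the filtration of $F$, we get subbundles
$$0=\W^0\subset\W^1\subset\dots\subset\W^r\subset V,\qquad \W^j/\W^{j-1}\cong R_x,$$
which depend holomorphically on $x$. Let $P^j$ be the orthogonal projection onto $\W^j$. Let $s_j\colon R_x\to\W^j\cap(\W^{j-1})^\perp$ lift a holomorphic isomorphism onto $\W^j/\W^{j-1}$, with $\|s_j\|^2=u$. Then, uniformly in $x$,
\begin{equation}\label{frames}
\sup|\nabla s_j|+\sup|s_j^*s_j-1|+\sup|\nabla P^j|=O(k^{-1/2}).
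\end{equation}
Indeed, if this holds for $j-1$, then $\Hom(R_x,V/\W^{j-1})$ has curvature $O(1/k)$, and Lemma \ref{est}(3) and (1) give it for $j$.

Choose coordinates $z^1,\dots,z^n$ on $W$ with $g_{a\bar b}(x)=\delta_{ab}$. The second fundamental form of $\W^j$ has components $\beta^j=(1-P^j)\nabla'P^j$ along $C$ and $b^j_a=(1-P^j)\partial_aP^j$ along $W$. Put
$$t_j=k^{1/2}\beta^js_j,\qquad y_{j,a}=k^{-1/2}b^j_as_j,\qquad f^j(x)=k^{-1}\sum_a\|b_a^j\|^2 .$$
The $t_j$ are bounded. Each $b_a^j$ is a holomorphic section over $C$ of $\Hom(\W^j,V/\W^j)$, which has curvature $O(1/k)$. By Lemma \ref{est}, $\sup|b^j_a|\lesssim\|b^j_a\|$. The same lemma shows that, for $y,y'$ among the $y_{j,a}$ and $s_j$,
\begin{equation}\label{scalar}
\sup|y'^*y-u^{-1}\langle y,y'\rangle|=O(k^{-1/2})\|y\|\|y'\|.
\end{equation}

\emph{Step 2: a degree bound.} We claim that
\begin{equation}\label{degree}
\int_Wf^j\omega^n\le(jnu+O(1/k))\int_W\omega^n .
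\end{equation}
Let $\bar F$ be the quotient of $F$ in the fixed filtration which gives rise to $\W^j$. Pull back $(\nu\times1)_*(\bar F\otimes\U)$ to $\widetilde W\times C$, where $\widetilde W$ is a resolution. Its fibre at a general $x$ is a direct sum indexed by the points of $\nu^{-1}\nu(x)$. Let $\mathcal G$ be the torsion-free quotient given by the summand at $x$. This sheaf does not depend on $k$, and $(\W^j)^\vee$ is generically the image of $S_k$ in $\mathcal G(k)$.

Embed $\mathcal G$ in a direct sum of line bundles. For general $c$, the image on $\widetilde W\times c$ then has degree at most $juk\,\theta^n\cdot W+O(1)$ against $\theta^{n-1}$. Sections of its determinant define the Pl\"ucker map $x\mapsto\W^j_{x,c}$. The pull-back of the Fubini--Study form under this map has trace $\sum_a|b^j_a(c)|^2$ with respect to $\omega$. Integrating over $c$ proves \eqref{degree}.

\emph{Step 3: the extensions are transverse to $W$.} In this step and the next, constants may depend on $x$. In the frame $(s_1,\dots,s_r)$, the bundle $\W^r$ is $(R_x^{\oplus r},\db+\alpha)$ with $\alpha$ strictly upper triangular. Differentiating $s_i^*s_j=0$ gives
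\begin{equation}\label{alpha}
k^{1/2}\alpha_{ij}=-t_i^*s_j+O(k^{-1/2}),\qquad i<j .
\end{equation}
Let $\Lambda$ be the local ring of $\nu^{-1}\nu(x)$ at $x$, and let $\kappa'_l$ be the harmonic forms of a basis of its tangent space. Write $\U|_{\operatorname{Spec}\Lambda\times C}$ as a deformation of the Dolbeault operator of $\U_x$. This identifies $\W^r$ and its flag with $(R_x^{\oplus r},\db+\alpha')$, where
$$\alpha'=\sum_lN_l\otimes\kappa_l'+(\text{terms of degree at least $2$ in the }N_l).$$
Here the $N_l$ are the strictly upper triangular matrices by which generators of the maximal ideal act on $T_x^\vee$. The coefficients of this polynomial do not depend on $k$.

The two descriptions differ by an upper triangular gauge transformation, whose diagonal entries are holomorphic and hence scalar. After changing the basis of $T_x^\vee$, it is $1+\gamma$ with $\gamma$ strictly upper triangular and $\int\tr\gamma_{ij}\,dc=0$. Thus
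$$\db\gamma+\alpha'(1+\gamma)=(1+\gamma)\alpha .$$
By ellipticity, $\sup|\gamma_{ij}|+\sum_l|(N_l)_{ij}|\lesssim\sup|\db\gamma_{ij}+\sum_l(N_l)_{ij}\kappa'_l|$. Induction on $j-i$ shows that $\gamma$ and the $N_l$ are $O(k^{-1/2})$. Hence
\begin{equation}\label{transverse}
\alpha_{ij}=\db\gamma_{ij}+\sum_l(N_l)_{ij}\kappa_l'+O(1/k).
\end{equation}

\emph{Step 4: near equality.} We prove by induction on $j$ that, along a subsequence and for almost every $x$, the following limits hold in $L^2(C)$:
\begin{align}
&y_{i,a}^*s_j\to0,\qquad t_i^*s_j\to0\qquad(i<j),\label{orth}\\
&\langle y_{j,a},y_{j,b}\rangle\to u\delta_{ab},\qquad t_j+\sum_ay_{j,a}\kappa_a^*\to0 .\label{fock}
\end{align}
Let $i<j$. By \eqref{alpha}, \eqref{scalar} and \eqref{fock} for $i$, we have $k^{1/2}\alpha_{ij}=\sum_am_a\kappa_a+o(1)$, where $m_a=u^{-1}\langle s_j,y_{i,a}\rangle$. The $\kappa_a$ and $\kappa'_l$ are linearly independent, because $\nu|_W$ is \'etale at $x$. Comparing harmonic parts with \eqref{transverse} gives $m_a\to0$. This proves \eqref{orth}.

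The mixed curvature of $\W^j/\W^{j-1}$ is the compression of $-(\beta^j)^*b_a^j+b_a^{j-1}(\beta^{j-1})^*$. The second term contributes $o(1)$ by \eqref{orth}. Transported to $R_x$ by $s_j$, the mixed curvature differs from $\kappa_a$ by an exact form. Put $Y^2=\sum_a\|y_{j,a}\|^2$. Pairing with $\kappa_b$, we find
\begin{equation}\label{pairing}
u\delta_{ab}=-\langle y_{j,a}\kappa_b^*,t_j\rangle+o(1+Y).
\end{equation}
Next, \eqref{bochner} in $\Hom(R_x,V/\W^{j-1})$ and \eqref{orth} give
$$\|t_j\|^2\le k\epsilon u+k\|(\beta^{j-1})^*s_j\|^2\le nu+o(1).$$
Let $\zeta=-\sum_ay_{j,a}\kappa_a^*$. By \eqref{scalar} we have $\|\zeta\|=(1+o(1))Y$, and by \eqref{pairing} we have $\langle\zeta,t_j\rangle=nu+o(1+Y)$. Cauchy--Schwarz now gives $\liminf Y^2\ge nu$.

Since $b^j_as_i=(1-P^j)b_a^is_i$ for $i\le j$, the limits already proved show that
$$f^j=(j-1)nu+(1+o(1))Y^2+o(1).$$
Thus $\liminf f^j\ge jnu$ almost everywhere. Together with \eqref{degree}, this forces $f^j\to jnu$ in $L^1(W)$. Along a subsequence, $Y^2\to nu$ almost everywhere. Then $\|\zeta-t_j\|\to0$, and substituting this in \eqref{pairing} gives the rest of \eqref{fock}.

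\emph{Step 5: Gaussian overlaps.} By \eqref{scalar}, \eqref{orth} and \eqref{fock}, the following hold along $W$, almost everywhere and uniformly in $c$.
\begin{enumerate}
\item[(a)] The second fundamental form of $\W^j$ in $\W^r$ is $o(k^{1/2})$.
\item[(b)] The curvature of $\W^j/\W^{j-1}$ is $-k\delta_{ab}+o(k)$.
\end{enumerate}
If a sequence of functions tends to zero in $L^1$, so do its averages over balls of radius $\rho k^{-1/2}$, locally on the smooth locus. Pass to a subsequence. For almost every $x_0$, write $x=x_0+k^{-1/2}z$ in coordinates orthonormal at $x_0$. Then on every ball in the variable $z$, statements (a) and (b) hold in measure and the $f^j$ are bounded in $L^1$.

Fix such an $x_0$ and a point $c$, and write $P_z$ for $P^r$ at $(x,c)$. We claim that
\begin{equation}\label{gauss}
\tr(P_zP_{z'})\to ru\,e^{-|z-z'|^2}\quad\text{locally in measure.}
\end{equation}
On a large ball, lift the Pl\"ucker map of $\W^j$ to a holomorphic map $\sigma_j$ into $\bigwedge^{ju}V_c$ without divisorial zeros. The current $dd^c\log|\sigma_j|$ has bounded mass. So on a smaller ball it has a potential bounded in $L^1$, and we may take this to be $\log|\sigma_j|$ after multiplying $\sigma_j$ by a unit. Shrinking the ball again, the $\sigma_j$ are bounded. They are also all bounded below at some point $z_0$, which we may assume converges to an interior point.

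Choose an orthonormal basis of $\W^r_{z_0}$ adapted to the flag. Contract each $\sigma_j$ with all but one of the first $ju$ basis vectors, omitting in turn each of the last $u$ of them. This gives a bounded holomorphic map $\mathbf f(z)\colon\C^{ru}\to V_c$, generically a frame adapted to the flag, which is bounded below at $z_0$. By Montel's theorem, the matrices $\mathbf f(z')^*\mathbf f(z)$ subconverge with all derivatives to a matrix $\Gamma(z,z')$. It is holomorphic in $(z,\bar z')$, and $\Gamma(z,z)$ is generically invertible.

For the metric $\Gamma(z,z)$ the flag is parallel by (a), so the curvature is $-\delta_{ab}$ by (b). Hence $e^{-|z|^2}\Gamma(z,z)$ is flat. Locally, therefore, $\Gamma(z,z')=e^{z\cdot\bar z'}h(z')^*h(z)$ with $h$ holomorphic and invertible. It follows that
$$\tr\big(\Gamma(z,z)^{-1}\Gamma(z',z)\Gamma(z',z')^{-1}\Gamma(z,z')\big)=ru\,e^{-|z-z'|^2},$$
first locally and then wherever the left side is defined, by real analyticity. The left side is the limit of $\tr(P_zP_{z'})$. Every subsequence has a further subsequence with this limit, so \eqref{gauss} follows.

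\emph{Step 6: counting.} Carry out the above for all components $W$. Give $Z_{\mathrm{red}}$ the measure $k^n\omega^n/n!$, and put $N_0=u\,e(F_k)k^n/n!$. Fix $\eta>0$ and $\rho>0$. Using grids in finitely many charts, choose cubes of diameter $O(k^{-1/2})$ at mutual distance at least $\rho k^{-1/2}$. We take them inside a fixed compact subset of the smooth locus, covering all but a fraction $\eta$ of each component.

Apply Lemma \ref{sieve} to the sections $s_j$, indexed by the pairs $(x,j)$ with $x$ in a cube. Then $N\ge(1-\eta)N_0$, and $N'\lesssim N/k$ by \eqref{frames}. Moreover $\sum_{i,j}|s_{i,x}^*s_{j,x'}|^2=\tr(P^r_xP^r_{x'})+o(1)$.

To estimate $N''$, write $x=x_0+k^{-1/2}z$ and $x'=x_0+k^{-1/2}z'$. Average over $z$ in the unit ball, and integrate over $x_0$ and $c$. We have $\int_{\C^n}e^{-|z|^2}\prod\frac i{2\pi}dz^a\wedge d\bar z^a=1$. So \eqref{gauss} and dominated convergence give $N''\le(1+o(1))N_0$. Therefore
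$$\rk V\ge(1-o(1))(1-\eta)^2\big(1-O(\rho^{-2})\big)^2N_0 .$$
Let $\eta\to0$ and $\rho\to\infty$.
\end{proof}

\subsection{The stability criterion}

\begin{theorem}\label{stab}
Let $F$ be a pure sheaf of dimension $n\ge1$ on $Z$. Suppose that every saturated $0\ne F'\subsetneq F$ satisfies $\epsilon(E_k(F'))>\epsilon(E_k(F))$ for all large $k$. Then $E_k(F)$ is stable for all large $k$.
\end{theorem}
\begin{proof}
Put $\delta(S)=\epsilon(E_k(F))\rk S-\df S$. This is additive in exact sequences. Suppose that $Q$ is a quotient of rank $o(k^n)$ of $E_k(G)$, with $G$ in a bounded family of dimension at most $n$. By \eqref{rr} and Proposition \ref{quot}, for large $k$,
\begin{equation}\label{gap}
\delta(Q)\ge\frac{\rk Q}{2k}+\operatorname{length}Q_{\mathrm{tors}} .
\end{equation}
If the theorem fails, then for infinitely many $k$ there is a stable $S_k\subsetneq E_k(F)$ with $\delta(S_k)\ge0$. Let $F_k'$ be the saturation of the subsheaf which it generates.

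We first show that the $F'_k$ form a bounded family. The fixed filtration of $F$ induces filtrations of $F'_k$ and $S_k$, with quotients $G'_i\subset G_i$ and $S_{k,i}\subset E_k(G'_i)$. Consider those $i$ with $G_i'\ne0$, and put $Q_i=E_k(G_i)/S_{k,i}$. By Proposition \ref{sub}, $\rk Q_i=o(k^n)$. So \eqref{rr} and \eqref{gap} give
$$0\le\delta(S_k)=\sum_i\big(\delta(E_k(G_i))-\delta(Q_i)\big)\le O(k^{n-2})-\frac1{2k}\sum_i\rk Q_i .$$
Thus $\rk Q_i=O(k^{n-1})$.

Fix $c\in C$ and embed $\U|_{W\times c}$ in $\OO_W(m)^{\oplus u}$, where $W$ is the support of $G_i$. Then
$$h^0(G_i'(k+m))\ge u^{-1}\rk S_{k,i}\ge e(G_i)k^n/n!-O(k^{n-1}).$$
The sheaf $G'_i$ has rank one on $W$, so it is semistable. The Le Potier--Simpson estimate \cite[Theorem 3.3.1]{HL} bounds the left side by $\frac{e(G_i)}{n!}\,[k+a_0\hat\mu(G_i')+O(1)]_+^n$, where $\hat\mu$ is the slope for $\mathcal L$. So the slopes of the $G_i'$, and hence those of the $F'_k$, are bounded below. Saturated subsheaves with slope bounded below form a bounded family, by Grothendieck's lemma \cite[Lemma 1.7.9]{HL}.

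In a bounded family, only finitely many polynomials occur as the rank and degree of $E_k$, and they are valid for uniformly large $k$. By hypothesis, therefore, $\delta(E_k(F'_k))\le0$ for large $k$, with equality only if $F_k'=F$. The quotient $Q=E_k(F'_k)/S_k$ has rank $o(k^n)$ by Proposition \ref{sub}, and
$$0\le\delta(S_k)=\delta(E_k(F'_k))-\delta(Q).$$
By \eqref{gap}, $F'_k=F$ and $Q=0$. This contradicts $S_k\ne E_k(F)$.
\end{proof}

\section{Hyperholomorphic bundles and derived equivalences}\label{sec2}

\subsection{Twisted sheaves}

For $B\in H^2(X,\Q)$, a \emph{$B$-twisted sheaf} is a sheaf twisted by a locally constant cocycle of roots of unity representing $\exp(2\pi iB)$. As the cocycle is locally constant, Hermitian metrics, Chern connections, Atiyah classes and Chern characters are defined as usual. Each $N\in\NS(X)_\Q$ is the first Chern class of an $N$-twisted line bundle $\OO(N)$. A twisted vector bundle can be normalised to have trivial determinant. On the manifolds considered here $H^3(-,\mathbf Z)=0$, so its twist is then of the above form.

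\begin{lemma}\label{untwist}
Let $Z\subset X$ be the support of a Lagrangian sheaf. Every $B_1\in H^2(X,\Q)$ orthogonal to $\NS(X)$ vanishes on an analytic neighbourhood of $Z$.
\end{lemma}
\begin{proof}
Let $\widetilde Z$ be a resolution of $Z_{\mathrm{red}}$. The kernel of $H^2(X,\Q)\to H^2(\widetilde Z,\Q)$ contains $\sigma$ in its complexification, so it contains $\NS(X)^\perp$. By \cite[8.2.7]{Del} it equals the kernel of the restriction to $Z$. Finally, $Z$ is a deformation retract of a neighbourhood.
\end{proof}

Choose a locally constant trivialisation of the cocycle on such a neighbourhood. A sheaf $F$ with compact support in it then becomes a $B_1$-twisted sheaf $F^\natural$ on $X$. This changes neither Chern characters nor the dg category of derived homomorphisms, since both are computed near the support. By GAGA we may work analytically throughout.

\subsection{Hyperholomorphic bundles}

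Let $Y$ be an irreducible holomorphic symplectic manifold of dimension $2n$ with a K\"ahler class $H$. The hyperk\"ahler metric in $H$ gives complex structures $I,J,K$, and a multiplicative action of $\mathrm{SU}(2)$ on forms and on cohomology. A twisted vector bundle is \emph{hyperholomorphic} if it has a Hermitian metric with $\mathrm{SU}(2)$-invariant curvature.

For such a bundle $E$, let $\mathcal A=A^{0,\bullet}(Y,\End E)$. Define $\jj\xi=J(\xi^*)$ and $\db_J=\jj^{-1}\db\,\jj$. The map $\jj$ is an antilinear graded anti-automorphism of $\mathcal A$ with $\jj^2=(-1)^{\deg}$, so $\db_J$ is a derivation.

\begin{theorem}[Verbitsky {\cite[\S\S2, 4]{V1}}]\label{verb}
A slope stable twisted vector bundle with $\mathrm{SU}(2)$-invariant $c_1$ and $c_2$ is hyperholomorphic. For a hyperholomorphic $E$ the following hold.
\begin{enumerate}
\item The differentials $\db$ and $\db_J$ anticommute, have the same Laplacian, and satisfy the $\db\db_J$-lemma.
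\item Multiplication by $\bar\sigma$ and its adjoint commute with the Laplacian and generate an $\mathfrak{sl}_2$. In particular $\bar\sigma^i\colon H^{n-i}(\mathcal A)\to H^{n+i}(\mathcal A)$ is bijective.
\item For a non-zero primitive class $\xi$ of degree $i\le n$, we have $\int_Y\tr(\xi\cdot\jj\xi)\,\bar\sigma^{n-i}\sigma^n\ne0$.
\end{enumerate}
\end{theorem}

In the twisted case the Hermite--Einstein metric is supplied by \cite{Per}. The rest concerns only the untwisted bundle $\End E$ and the trace of the curvature. In (3), $\jj$ acts on cohomology through harmonic forms, and the integrand is pointwise a fixed non-zero multiple of $|\xi|^2$.

\subsection{Markman's equivalences}\label{llv}

Let $\widetilde H(X)=\Q\alpha\oplus H^2(X,\Q)\oplus\Q\beta$. We extend the Beauville--Bogomolov form so that $\alpha,\beta$ are isotropic and orthogonal to $H^2$, with $(\alpha,\beta)=-1$. The Looijenga--Lunts--Verbitsky algebra $\mathfrak{so}(\widetilde H)=\bigwedge^2\widetilde H$ acts on $H^*(X)$ and preserves the Mukai pairing \cite{LL,Tae}. We use the following facts, for $x\in H^2$.
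\begin{itemize}
\item Up to sign, $\beta\wedge x$ is cup product with $x$. Multiplication by $e^x$ corresponds to an isometry which fixes $\beta$ and sends $\alpha$ to $\alpha+x+\frac12(x,x)\beta$.
\item For $x$ K\"ahler, $\alpha\wedge x$ is a multiple of the dual Lefschetz operator.
\item A multiple $\Lambda$ of $\alpha\wedge\bar\sigma$ satisfies $[\Lambda,\sigma\cup]=n-p$ on $H^{p,q}$.
\item The complexified Lie algebra of the $\mathrm{SU}(2)$ attached to a K\"ahler class $x$ is $\bigwedge^2\langle x,\sigma,\bar\sigma\rangle$.
\end{itemize}

\begin{theorem}[Markman \cite{Mar}, Kapustka--Kapustka \cite{KK}]\label{markman}
Let $h\in\NS(X)_{\mathbf R}$ be ample with $h^\perp\cap\NS(X)=0$. There are a projective $Y$ of $K3^{[n]}$-type, a Hodge isometry $\psi\colon H^2(X,\Q)\to H^2(Y,\Q)$ with $\psi(h)$ ample, and a twisted vector bundle $\U$ on $X\times Y$ with trivial determinant, such that the following hold.
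\begin{enumerate}
\item $\U$ is hyperholomorphic for a product hyperk\"ahler structure with K\"ahler class $(h,\psi(h))$.
\item $\U$ is the kernel of an equivalence $\Phi$ from the derived category of $B$-twisted sheaves on $X$, for some $B$, to a twisted derived category of $Y$.
\item The correspondence $\phi=[\ch(\U)\sqrt{\td_{X\times Y}}]_*$ is an isometry of Mukai pairings and maps $H^i(X)$ to $H^{4n-i}(Y)$. It intertwines the two Lie algebras through an isometry $\widetilde H(X)\to\widetilde H(Y)$, which exchanges the lines $\Q\alpha,\Q\beta$ and restricts to $\pm\psi$.
\end{enumerate}
\end{theorem}

Markman constructs a kernel on a product of Hilbert schemes. He deforms it along every chain of diagonal twistor lines whose nodes have trivial Picard group, and such chains reach every manifold of $K3^{[n]}$-type \cite[Lemma 5.7, Theorem 8.4]{Mar}. Our condition on $h$ says that a very general fibre of its twistor line has trivial Picard group. So we may end the chain with that line, which gives (1). Statement (2) is \cite[Theorem 2.3]{KK}, and (3) is in \cite[\S1.1]{Mar}. See \cite[\S1]{MSYZ} for a summary.

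\section{Branes on manifolds of \texorpdfstring{$K3^{[n]}$}{K3[n]}-type}\label{sec3}

\subsection{The transform of a brane}\label{transform}

Fix a bounded set $\mathfrak B$ of branes.

\begin{lemma}\label{open}
The members of $\mathfrak B$ remain branes when $A$ is replaced by any ample class $A'$ close to $A$.
\end{lemma}
\begin{proof}
By noetherian induction, the members $F$ of $\mathfrak B$ have a bounded family of filtrations whose quotients $G_i$ are torsion-free of rank one on integral supports. For $F'\subset F$ we have $w(F')=\sum_{i\in I}w(G_i)-\gamma$ for some $I$, where $\gamma$ is the class of an effective $(n-1)$-cycle. The first term takes finitely many values. For $A'$ near $A$ we have $\gamma\cdot A'^{n-1}\ge\frac12\gamma\cdot A^{n-1}$. So the stability inequality is automatic unless $\gamma$ has bounded degree. This leaves finitely many strict inequalities.
\end{proof}

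Choose $h$ as in Theorem \ref{markman} inside this neighbourhood of $A$, and let $u=\rk\U$. Each $\U_x$ is simple, since $\Phi$ is an equivalence, and is Hermite--Einstein for $\psi(h)$. The implicit function theorem and the compactness of $X$ show that all $\U_x$ admit Hermite--Einstein metrics for every K\"ahler class near $\psi(h)$.

Write $B=B_0+B_1$ with $B_0\in\NS(X)_\Q$ and $B_1\perp\NS(X)$. The rays through $D+B_0+\NS(X)$ are dense in $\NS(X)_{\mathbf R}$. By Lemma \ref{open} we may therefore change $A$ so that $A\in D+B_0+\NS(X)$, the class $H=\psi(A)$ is ample, and all $\U_x$ are Hermite--Einstein for $H$. Fix $m$ such that $mA$ is integral and very ample. From now on $t$ is a positive integer with $t\equiv1\bmod m$.

\begin{lemma}\label{curve}
There is a smooth complete intersection curve $C\subset Y$, of class proportional to $H^{2n-1}$, such that $x\mapsto\U_x|_C$ embeds $X$ in a moduli space of stable bundles on $C$. The theta class on $X$ is a positive multiple of $A$. For $\xi\in H^*(X)$,
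$$\int_Y\phi(\xi)\cdot[\mathrm{pt}]=u\int_X\xi,\qquad\int_Y\phi(\xi)\cdot[C]=-u\int_X\theta\,\xi .$$
\end{lemma}
\begin{proof}
The twist on a curve is removed by a twisted line bundle. The bundles $\End\U_x$ are polystable with fixed Chern classes, so their stable summands have bounded discriminant. By the effective restriction theorem \cite[Theorem 5.2]{Lan}, all $\End\U_x|_C$ are polystable if $C$ is cut out successively by smooth divisors of large enough degree. By the Koszul complex and Serre vanishing, we may also arrange that restriction to $C$ is bijective on each $\Hom(\U_x,\U_{x'})$ and injective on each $\Ext^1(\U_x,\U_x)=T_xX$.

A simple bundle $V$ on $C$ with $\End V$ polystable is stable. Indeed, it is semistable. If $V'\subset V$ has the same slope, then the surjection $\mathcal Hom(V,V')\to\mathcal End(V')$ splits, because its source is polystable of degree $0$. So $V'$ is a direct summand. This proves the first assertion.

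Since $\phi$ reverses degrees, the two integrals depend only on the components of $\xi$ in degrees $4n$ and $4n-2$. The formulas then follow from the definition of $\phi$ and \eqref{theta}. As $\phi$ is an isometry, $\theta$ is proportional to $\phi^{-1}[C]$. Now $[C]$ is proportional to $(\alpha\wedge H)[\mathrm{pt}]$. So $\phi^{-1}[C]$ is proportional to $(\beta\wedge A)\cdot1=\pm A$. The factor is positive because $\theta$ is a K\"ahler class.
\end{proof}

The isometry of $\widetilde H$ attached to $\phi\circ e^{tA}$ sends $\beta$ to a multiple of $\alpha$. It sends $\alpha$ to a multiple of $e^{-2\lambda}\alpha$, for a non-zero $\lambda\in\Q H$ depending on $t$. Put $g_t=e^\lambda\circ\phi\circ e^{tA}$. Then $g_t$ maps the plane $\langle\alpha,\beta\rangle$ onto $\langle e^\lambda\alpha,e^{-\lambda}\alpha\rangle$. This plane contains $H$, which spans its line of vectors without $\alpha$-component. Hence $g_t$ identifies the Lie algebra of the $\mathrm{SU}(2)$ attached to $H$ with
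\begin{equation}\label{su2}
\textstyle\bigwedge^2\big\langle\,\alpha-\frac12t^2(A,A)\beta,\ \sigma,\ \bar\sigma\,\big\rangle .
\end{equation}
For sheaves supported near a fixed Lagrangian subvariety, use Lemma \ref{untwist} to define
$$\Phi_t(F)=\Phi\big(F^\natural\otimes\OO(tA-D)\big)\otimes\OO(\lambda).$$
This functor is fully faithful at the dg level. By Riemann--Roch, $\ch(\Phi_tF)\sqrt{\td_Y}=g_t\,v^D(F)$.

\begin{theorem}\label{dual}
For $F\in\mathfrak B$ and all large $t$, $\Phi_t(F)$ is a twisted vector bundle which is slope stable and hyperholomorphic for $H$.
\end{theorem}
\begin{proof}
It is a vector bundle by Serre vanishing. Let $Z$ be the scheme-theoretic support of $F$. On $Z\times C$, the family $\U\otimes\OO(A-D)$ becomes an untwisted universal bundle. With $\mathcal L=\OO(mA)$ we are in the situation of \S\ref{sec1}. Up to a line bundle, $\Phi_t(F')|_C$ is $E_k(F')$ with $k/a_0=(t-1)/m$.

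Write $\theta=c_0A$. For $0\neq F'\subset F$, Lemma \ref{curve} gives
$$\epsilon(E_k(F'))=c_0\frac{\int Ae^{tA}v^D(F')}{\int e^{tA}v^D(F')}=\frac{c_0n}t-\frac{c_0n}{t^2}\cdot\frac{w(F')\cdot A^{n-1}}{[F']\cdot A^n}+O(t^{-3}).$$
Since $F$ is a brane, Theorem \ref{stab} applies, and $\Phi_t(F)|_C$ is stable for large $t$. Stability is open, so the restriction to a general complete intersection of the same degrees is stable as well. Hence $\Phi_t(F)$ is slope stable.

The class $[F]$ has type $(n,n)$ and is killed by $\sigma$ and $\bar\sigma$. So it is a highest weight vector of weight zero for $\bigwedge^2\langle\alpha,\beta,\sigma,\bar\sigma\rangle\cong\mathfrak{sl}_2\times\mathfrak{sl}_2$, and is therefore invariant. This algebra contains \eqref{su2}. Thus $\ch(\Phi_tF)\sqrt{\td_Y}=g_t[F]$ is $\mathrm{SU}(2)$-invariant. So is $\td_Y$, and hence so is $\ch(\Phi_tF)$. Theorem \ref{verb} completes the proof.
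\end{proof}

For a finite set $\mathfrak B$, we trivialise the twist near the union of the supports and take one large $t$. This gives Theorem \ref{main3}.

\subsection{Formality}

\begin{theorem}\label{formal}
The dg category spanned by all branes is formal.
\end{theorem}
\begin{proof}
Consider first finitely many branes $F_i$, and put $E=\bigoplus\Phi_t(F_i)$ with $t$ large. Their dg category is described by the algebra $\mathcal A=A^{0,\bullet}(Y,\End E)$ together with the projections onto the summands. These projections are parallel. By Theorem \ref{verb}(1) and the argument of \cite{DGMS}, the maps
$$(\mathcal A,\db)\longleftarrow(\ker\db_J,\db)\longrightarrow\big(H(\mathcal A,\db_J),0\big)$$
are quasi-isomorphisms of dg algebras, as in \cite{Bec,MO}. They respect the projections. So every finite full subcategory is formal.

Now let $\mathcal C$ be a minimal model of the whole category, with codifferential $\mathrm d$ and Kaledin cocycle $\mathrm k_{\mathcal C}$. By the criterion in \cite[\S2]{Mla}, a minimal $\mathrm A_\infty$-category over $\C$ is formal if and only if $[\mathrm d,\chi]=\mathrm k_{\mathcal C}$ for some Hochschild cochain $\chi$ with components of arity at least two.

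The morphism spaces are finite-dimensional. So this is a system of linear equations, each involving finitely many objects and finitely many unknowns. Every finite subsystem is solvable by the first paragraph. A system of linear equations over a field with this property is solvable.
\end{proof}

\subsection{Moduli spaces}

A pure $n$-dimensional sheaf is Lagrangian if and only if $\sigma\bar\sigma A^{n-2}\cdot[F]=0$, and slope stability is open. So the branes with a given class form an open subspace $\M$ of the algebraic space of simple sheaves. It is of finite type by \cite[Theorem 3.3.7]{HL}. Let $\widetilde\M$ be the normalisation of $\M_{\mathrm{red}}$.

\begin{theorem}\label{moduli}
The completion of $\M$ at $F$ is that of the cone $Q=\{a\in\Ext^1(F,F):a^2=0\}$ at the origin. The space $\widetilde\M$ is smooth and carries a holomorphic symplectic form.
\end{theorem}
\begin{proof}
The deformations of $F$ are controlled by $\mathrm{RHom}(F,F)$ \cite{FIM}. So the first assertion follows from formality, as in \cite{GM}. We make the choices of \S\ref{transform} with $\mathfrak B=\M$. Given $F$, put $E=\Phi_t(F)$ for large $t$, and identify $\Ext^\bullet(F,F)$ with $H^\bullet(\mathcal A)$.

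\emph{Step 1: smoothness.} This step is a direct version of Verbitsky's argument \cite{V2}. Let $a\in Q$ and $b=\jj a$. Then $b^2=0$, and $\xi=ab+ba$ satisfies $\jj\xi=\xi$. Being a graded commutator, $\xi$ has trace zero. As $E$ is simple, this means that $\xi$ is primitive. Moreover
$$\tr\xi^2=\tr(abab+baba)=0 .$$
By Theorem \ref{verb}(3), $\xi=0$. Hence $\C a+\C\,\jj a\subset Q$.

So $Q$ is invariant under the unit quaternions. This group is connected, and hence preserves each irreducible component $Q_0$. The smooth locus of $Q_0$ is then a complex submanifold for two anticommuting complex structures. Its second fundamental form is bilinear for both, so it vanishes. Thus $Q_0$ is a linear subspace stable under $\jj$. It follows that $\widetilde\M$ is smooth, and that its tangent space at a point over $F$ is one of the $Q_0$.

\emph{Step 2: a closed $2$-form.} Let $\mathcal F$ be a local universal family over $\widetilde\M$. The class $v^D(\mathcal F)$ in Hodge cohomology has a K\"unneth component
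$$\tau\in H^0(\widetilde\M,\Omega^2)\otimes\bigoplus_iH^{i,i+2}(X),$$
which does not depend on the choice of $\mathcal F$. Its coefficients are closed forms \cite[Theorem 2.2]{KM}. Put
$$\varpi=\int_X\tau\,\sigma A^{n-1}.$$
This is a closed holomorphic $2$-form on all of $\widetilde\M$, and it does not depend on $t$.

\emph{Step 3: non-degeneracy.} Let $a,b\in Q_0$. Over a small polydisc, the supports of $\mathcal F$ stay in the neighbourhood where the twist is trivialised, and $\Phi_t(\mathcal F)$ is a family of bundles. Let $\tau_Y$ be the analogous component of its Mukai vector. Riemann--Roch in Hodge cohomology \cite{OTT}, applied after tensoring with a fixed bundle of opposite twist on $Y$, gives $\tau_Y(a,b)=g_t\,\tau(a,b)$.

The restriction of the Atiyah class of a family to a fibre is the sum of the Atiyah class of the fibre and the Kodaira--Spencer class. So $\tau_Y(a,b)$ is represented by $\sqrt{\td_Y}$ times a sum of traces of products of $a$, $b$ and the curvature of $E$. Its component in $H^{0,2}(Y)$ is a non-zero multiple of $\tr(ab)$.

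The operator $\bar\sigma\wedge H$ acts on forms as a parallel derivation of type $(-1,1)$. It kills $(0,1)$-forms and invariant forms, so it kills $\tau_Y(a,b)$. By \eqref{su2}, $\tau(a,b)$ is killed by $\bar\sigma\wedge(\alpha-\frac12t^2(A,A)\beta)$ for all large $t$. Therefore
$$\bar\sigma\cup\tau(a,b)=0,\qquad\Lambda\,\tau(a,b)=0 .$$
The relations in \S\ref{llv} show that $\Lambda(A^i)$ is a multiple of $\bar\sigma A^{i-2}$, and that
$$\Lambda(\sigma^2A^i)=2(n-1-i)\,\sigma A^i+\sigma^2\Lambda(A^i).$$
Pairing with $\tau(a,b)$, we find $\int_X\tau(a,b)\,\sigma A^i=0$ for $i\ne n-1$. Hence
$$\int_Xe^{tA}\tau(a,b)\,\sigma=\frac{t^{n-1}}{(n-1)!}\,\varpi(a,b).$$
The left side computes the component of $e^{tA}\tau(a,b)$ in the line $H^{2n-2,2n}(X)$, and $\phi$ maps this line isomorphically onto $H^{0,2}(Y)$. So $\varpi(a,b)$ vanishes if and only if $\tr(ab)$ does. By Theorem \ref{verb}(3), $\varpi(a,\jj a)\ne0$ for every non-zero $a\in Q_0$. Thus $\varpi$ is non-degenerate.
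\end{proof}

\begin{proof}[Proof of Corollary \ref{compact}]
The Mukai vector is constant on $\mathcal N$, and a pure sheaf of rank one on an integral support has no proper non-zero saturated subsheaf. So every member of $\mathcal N$ is a brane, and the projective variety $\mathcal N$ is an irreducible component of $\M_{\mathrm{red}}$. Its normalisation is a connected component of $\widetilde\M$.
\end{proof}

\end{document}
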